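\documentclass{amsart}
\usepackage{hyperref}
\usepackage{amsmath, amsthm, amsfonts, mathtools, amssymb}
\usepackage{enumitem}

\title{Amenable covers and the covolume of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\AME}{\mathcal{AME}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
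\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\simp}{simp}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\str}{st}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\begin{abstract}
	Let~$\Gamma$ be a torsion-free irreducible lattice of cohomological dimension~$n$ in a semisimple Lie group.
	We bound the covolume of~$\Gamma$ linearly by the number of $n$-simplices in any model for~$B\Gamma$, by the number of components of the $(n+1)$-fold intersections in any amenable cover, and by the $n$-th power of the minimal volume entropy.
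	The only lattices that we do not treat are those commensurable with~$\SL_m(\IZ)$ for~$3\le m\le 8$.
	For non-uniform lattices of higher rank this gives a converse to a theorem of Gelander. It applies in cases where the simplicial volume and all $\ell^2$-Betti numbers are zero.
\end{abstract}

\maketitle

\section{Introduction}

One can measure a space by the number of simple pieces needed to build it, and one expects that a locally symmetric space of large volume needs many pieces.
The pieces may be simplices, or they may be the much more flexible \emph{amenable} open sets, those whose path components have fundamental groups with amenable image in the fundamental group of the space.
The \emph{amenable category}~$\cat_\AME(\Gamma)$ of a group~$\Gamma$ is the least~$k$ such that~$B\Gamma$ has an open cover by~$k+1$ amenable sets, or equivalently an amenable open cover of multiplicity at most~$k+1$~\cite{CLM}. It is at most the cohomological dimension~$\cd(\Gamma)$.

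Li~\cite{Li} computed the amenable category of right-angled Artin groups. Completing work of Bregman--Clay~\cite{BC} and Haulmark--Schreve~\cite{HS}, he deduced that such a group has positive minimal volume entropy exactly when its amenable category is maximal. A cohomological criterion for maximality was recently given in~\cite{EM}.
These results decide whether top-dimensional pieces are needed. Here we ask how many are needed.

Let~$\Gamma$ be a group that has a finite model for~$B\Gamma$ of dimension~$n=\cd(\Gamma)$. We consider three invariants:
\begin{itemize}
	\item $\simp(\Gamma)$, the least number of $n$-simplices in a simplicial model for~$B\Gamma$ of any dimension;
	\item $\cov(\Gamma)$, the least total number of path components of the $(n+1)$-fold intersections in an amenable open cover of a model for~$B\Gamma$;
	\item $\omega(\Gamma)$, the minimal volume entropy (Section~\ref{sec:entropy def}).
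\end{itemize}
Open stars show that~$\cov(\Gamma)\le \simp(\Gamma)$, and~$\cov(\Gamma)$ is non-zero if and only if~$\cat_\AME(\Gamma)=n$.
Bregman and Clay~\cite{BC} suggest regarding the $n$-th power of the minimal volume entropy as a replacement for the simplicial volume when no fundamental class is available.
The basic test for such a replacement is whether it detects the volume of locally symmetric spaces.

For closed locally symmetric spaces of non-compact type, the volume is detected by the simplicial volume. This is due to Gromov and Thurston~\cite{Gromov,Thurston} in rank one, and to Lafont--Schmidt~\cite{LaS} and Bucher~\cite{Bucher} in general.
For non-uniform lattices of higher rank the usual tools can all fail. Consider the torsion-free subgroups of finite index in~$\SL_m(\IZ)$ for~$m\ge 4$:
\begin{itemize}
	\item the associated manifolds have simplicial volume zero, as do all locally symmetric spaces of $\IQ$-rank at least three~\cite{LoS};
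	\item all $\ell^2$-Betti numbers are zero~\cite{Borel85,CG};
	\item deep principal congruence subgroups have classifying spaces with sublinearly many cells in each dimension up to~$m-2$~\cite{ABFG}.
\end{itemize}
The Lipschitz simplicial volume of these manifolds is positive~\cite{LoS}, but it depends on the metric near infinity. Our main result is that the three homotopy invariants above do detect the volume.
Call a lattice \emph{exceptional} if it is abstractly commensurable with~$\SL_m(\IZ)$ for some~$3\le m\le 8$.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:main intro}
	Let~$G$ be a connected semisimple Lie group with trivial centre and without compact factors, and let~$X$ be its symmetric space. There is a constant~$c>0$ such that every non-exceptional torsion-free irreducible lattice~$\Gamma\subset G$ satisfies
	\[
		\min\bigl\{\simp(\Gamma),\ \cov(\Gamma),\ \omega(\Gamma)^{\cd(\Gamma)}\bigr\}\ \ge\ c\cdot \vol(\Gamma\backslash X) \,.
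	\]
\end{thm}

We do not know whether the inequality holds for the six exceptional commensurability classes (Remark~\ref{rem:exceptions}).

Gelander~\cite{Gelander} proved that a non-compact arithmetic manifold~$\Gamma\backslash X$ is homotopy equivalent to a simplicial complex with at most~$C\cdot\vol(\Gamma\backslash X)$ simplices, where~$C$ depends only on~$X$. Theorem~\ref{thm:main intro} is the converse, and it needs no bound on the degrees of the vertices. Since metrics lift to finite covers, we obtain in particular the following.

\begin{cor}
	If~$G$ has real rank at least two, then~$\simp(\Gamma)$ and~$\cov(\Gamma)$ lie between two positive multiples of~$\vol(\Gamma\backslash X)$, uniformly over all non-uniform lattices~$\Gamma$ as in Theorem~\ref{thm:main intro}.

	If~$m\ge 9$ and~$\Gamma_0\subset\SL_m(\IZ)$ is torsion-free of finite index, then~$\omega(\Gamma)^{m(m-1)/2}$ lies between two positive multiples of~$[\Gamma_0:\Gamma]$, uniformly over all finite index subgroups~$\Gamma\subset\Gamma_0$.
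\end{cor}

Linear lower bounds for the size of arbitrary classifying spaces are also known in negative curvature, by work of Cooper~\cite{Cooper}, Delzant--Potyagailo~\cite{DP}, and Lazarovich~\cite{Lazarovich}.
The criterion for positive minimal volume entropy used in~\cite{BS,BC,HS,Li} gives a lower bound that does not grow in finite covers.

Lattices of non-zero Euler characteristic are handled by a much shorter argument, which applies to all duality groups.

\begin{thm}[Propositions~\ref{prop:covers}, \ref{prop:entropy}, and~\ref{prop:duality}]\label{thm:duality intro}
	Let~$\Gamma$ be a residually finite duality group with a finite model for~$B\Gamma$ of dimension~$n=\cd(\Gamma)\ge1$. Then
	\[
		\min\bigl\{\simp(\Gamma),\ \cov(\Gamma),\ \omega(\Gamma)^n\bigr\}\ \ge\ 2^{-n-1}\sum_k b^{(2)}_k(\Gamma) \,.
	\]
\end{thm}

This extends to residually finite duality groups the vanishing theorem of Sauer~\cite{Sauer09} for closed aspherical manifolds with a small amenable cover. By~\cite{Harer,HZ} and~\cite{BF,BV}, it gives lower bounds linear in the index for the torsion-free finite index subgroups of infinite mapping class groups of punctured or closed oriented surfaces, and of~$\Out(F_k)$ for~$k\ge2$.

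We outline the proof of Theorem~\ref{thm:main intro}. Let~$r$ be the $\IQ$-rank, so that~$n=\dim X-r$. Straightening the $n$-simplices of a model for~$B\Gamma$ gives a set~$Z\subset X$ of codimension~$r$. By Poincar\'e duality, the complement of~$Z$ admits an equivariant chain map to the rational Tits building. We intersect~$Z$ with a random translate of the symmetric space of a suitable subgroup~$H\subset G$. The $\ell^2$-homology of this translate cannot be carried by the building, so~$Z$ must meet its $r$-skeleton with definite probability. If a single straight simplex is met only by a bounded measure of translates, there must be many simplices.

For most lattices the last condition follows from a bound on the volume of straight $n$-simplices. For~$\SL_m(\IZ)$ this is not enough, because~$X$ contains the totally geodesic submanifolds~$\IR\times \SL_{m-1}(\IR)/\SO(m-1)$ of dimension exactly~$n$, along which straight simplices become arbitrarily long. We choose~$H$ so that its orbits are never transverse to these submanifolds, and we prove a volume estimate that disregards them (Proposition~\ref{prop:projective}).

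\section{Preliminaries}

\subsection{Minimal volume entropy}\label{sec:entropy def}
Let~$B$ be a finite connected simplicial complex of dimension~$n$ with a piecewise Riemannian metric. Its \emph{volume entropy}~$\ent(B)$ is the exponential growth rate of the volume of balls in the universal covering~$\widetilde B$. This is also the exponential growth rate of an orbit of~$\pi_1(B)$. Following~\cite{BC}, we let~$\omega(\Gamma)$ be the infimum of~$\ent(B)\vol(B)^{1/n}$ over all such models for~$B\Gamma$ of dimension~$n=\cd(\Gamma)$.
For a group with a finite classifying space such models exist whenever~$n\ne 2$. The lattices with~$n=2$ that we consider are fundamental groups of closed surfaces and of cusped hyperbolic $3$-manifolds, and they also have such models.

\subsection{Symmetric spaces}\label{sec:symmetric}
Let~$G$ be as in Theorem~\ref{thm:main intro}. We give~$X=G/K$ the Killing metric and write~$o$ for its basepoint and~$d$ for its dimension. The Haar measure of~$G$ is normalised to project to the Riemannian volume.
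Let~$\fg=\fk\oplus\fp$ be the Cartan decomposition, let~$\fa\subset\fp$ be maximal abelian of dimension~$\rho$, and write~$\fp=\fa\oplus\bigoplus_{\alpha>0}\fp_\alpha$ with multiplicities~$m_\alpha=\dim\fp_\alpha$.
For a unit vector~$v\in\fa$, the Busemann function of the ray in direction~$v$ is convex and real analytic. Its gradient at~$o$ is~$-v$, and its Hessian at~$o$ acts by~$0$ on~$\fa$ and by~$|\alpha(v)|$ on~$\fp_\alpha$.

The group~$G$ has \emph{equal rank} if it has a compact Cartan subgroup. The $\ell^2$-Betti numbers of a lattice in~$G$ vanish outside degree~$d/2$. In degree~$d/2$ they are proportional to the covolume, and non-zero exactly if~$G$ has equal rank~\cite{Borel85,CG,Gaboriau}, \cite[Theorem~5.12]{Lueck}. Up to local isomorphism, the simple groups that do not have equal rank are:
\begin{enumerate}[label=\textup{(\alph*)}]
	\item\label{type:mult} the complex groups, $\SL_m(\IH)$, $E_{6(-26)}$, and~$\SO(p,1)$ with~$p\ge3$ odd;
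	\item\label{type:SO} $\SO(p,q)$ with~$p\ge q\ge 3$ both odd and~$p\ge 5$;
	\item\label{type:E6} $E_{6(6)}$;
	\item\label{type:SL} $\SL_m(\IR)$ with~$m\ge 3$.
\end{enumerate}
In type~\ref{type:mult} all multiplicities are at least two.

For a subspace~$V\subset\fa$, let~$N(V)$ be the sum of~$m_\alpha$ over the positive roots that do not vanish on~$V$. We will use the following observation, which is proved by taking traces over~$V$. If a set~$S$ of positive roots satisfies~$\sum_{\alpha\in S}m_\alpha\alpha(v)^2/|\alpha|^2\ge t|v|^2$ for all~$v\in\fa$, then
\begin{equation}\label{eqn:trace}
	\sum_{\alpha\in S,\ \alpha|_V\ne 0}m_\alpha\ \ge\ t\cdot\dim V \,.
\end{equation}

\begin{lem}\label{lem:roots}
	Suppose that~$X$ is irreducible, and neither a real hyperbolic space nor~$\SL_m(\IR)/\SO(m)$. Let~$V\subset \fa$ have dimension~$j\ge 1$. Then~$N(V)\ge 2j$. If~$G$ does not have equal rank, then~$N(V)\ge 2j+\rho$.
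	\begin{proof}
		The Weyl group acts irreducibly on~$\fa$, so~\eqref{eqn:trace} gives~$N(V)\ge j(d-\rho)/\rho$. An irreducible root system other than~$A_1$ and~$A_2$ has at least~$2\rho$ positive roots, and our assumption excludes~$A_1$ and~$A_2$ with multiplicity one. Hence~$d-\rho\ge2\rho$, which proves the first claim.

		For a suitable base, the roots vanishing on~$V$ are those in the span of a set of simple roots that omits at least~$j$ of them. We count the roots involving one omitted simple root, and in addition the other omitted simple roots. This gives~$N(V)\ge N_1+(j-1)\min_\alpha m_\alpha$, where~$N_1$ is the least dimension of~$G/P$ for a proper parabolic subgroup~$P$.
		In type~\ref{type:mult} we have~$N_1\ge2\rho$ and~$\rho\ge2$, so~$N(V)\ge 2j+\rho$. In type~\ref{type:E6} we have~$N_1=16$, and~$15+j\ge 2j+6$. In type~\ref{type:SO} we have~$N_1=p+q-2$, which suffices for~$j\le p-3$. For larger~$j$ we have~$j\ge3$, and the first estimate gives~$N(V)\ge (p-1)j\ge 2j+q$.
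	\end{proof}
\end{lem}

\subsection{Non-uniform lattices}\label{sec:lattices}
Let~$\Gamma\subset G$ be a torsion-free non-uniform irreducible lattice and let~$M=\Gamma\backslash X$. If~$\rho\ge2$, then~$\Gamma$ is arithmetic~\cite{Margulis}. In this case let~$r$ be its $\IQ$-rank and~$T$ its rational Tits building. If~$\rho=1$, let~$r=1$ and let~$T$ be the discrete set of parabolic fixed points. We use the following facts from reduction theory~\cite{BorelSerre,GR}.
\begin{enumerate}[label=\textup{(R\arabic*)}]
	\item\label{R:building} The complex~$T$ is homotopy equivalent to a wedge of $(r-1)$-spheres and has dimension~$r-1$. The group~$\Gamma$ acts on it without inversions and with finitely many orbits of simplices.
	\item\label{R:boundary} The manifold~$M$ is the interior of a compact oriented manifold~$\Gamma\backslash\overline X$, and there is a $\Gamma$-map~$\partial\overline X\to T$. The group~$\Gamma$ is a duality group of dimension~$n=d-r$.
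	\item\label{R:Busemann} To the vertices~$\xi$ of~$T$ one can assign, $\Gamma$-equivariantly, positive multiples~$b_\xi$ of Busemann functions. For a simplex~$\sigma$ of~$T$, the centres of the functions~$(b_\xi)_{\xi\in\sigma}$ lie in one closed Weyl chamber at infinity, and their gradients have linearly independent projections to each irreducible factor of~$X$.
	\item\label{R:volume} For every simplex~$\sigma$ and~$D>0$, the set~$\{x\in X\mid |b_\xi(x)|\le D\text{ for all }\xi\in\sigma\}$ has finite volume modulo the stabiliser~$\Gamma_\sigma$.
\end{enumerate}
The functions~$(b_\xi)_{\xi\in\sigma}$ are logarithmic coordinates on the split component of the rational parabolic subgroup~$P$ corresponding to~$\sigma$. By irreducibility, this component projects injectively to each simple factor of~$G$. In particular, $r$ is at most the real rank of each factor. Property~\ref{R:volume} says that~$\Gamma_\sigma$ is a lattice in the common kernel of the absolute values of the rational characters of~$P$.

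\subsection{Von Neumann dimension}\label{sec:dimension}
For a von Neumann algebra~$\calM$ with a faithful normal tracial state, we use L\"uck's dimension of arbitrary $\calM$-modules. It is additive in short exact sequences and continuous along increasing unions. On Hilbert modules it is the usual von Neumann dimension, and a submodule of a Hilbert module has the same dimension as its closure. See~\cite[Chapter~6]{Lueck} and~\cite[Appendix~A]{KPV}.

\section{Counting top-dimensional simplices}

In this section~$\Gamma$ is a group with a finite model for~$B\Gamma$ of dimension~$n=\cd(\Gamma)\ge1$. We introduce a common lower bound for our three invariants.

\begin{defn}
	Let~$\kappa(\Gamma)$ be the least number of orbits of $n$-simplices in a free simplicial $\Gamma$-complex~$Y$ that admits a $\Gamma$-map~$E\Gamma\to Y$. We set
	\[
		\kappa^\infty(\Gamma)\coloneqq\inf\Bigl\{\frac{\kappa(\Gamma')}{[\Gamma:\Gamma']}\Bigm| \Gamma'\subset\Gamma\text{ of finite index}\Bigr\} \,.
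	\]
\end{defn}

\subsection{Amenable covers}
The idea of turning an amenable cover into small nerves of finite covers is due to Sauer~\cite{Sauer09,Sauer16}. We carry it out with random orderings, as in min-wise hashing~\cite{Broder}.

\begin{prop}\label{prop:covers}
	If~$\Gamma$ is residually finite, then~$\kappa^\infty(\Gamma)\le\cov(\Gamma)\le\simp(\Gamma)$.
	\begin{proof}
		Take a cover realising~$\cov(\Gamma)$, and let~$Y$ be the nerve of the cover of~$E\Gamma$ by the path components of the preimages of its members. Then~$Y$ has amenable vertex stabilisers and at most~$\cov(\Gamma)$ orbits of $n$-simplices. A partition of unity and simplicial approximation give a finite simplicial model~$B$ for~$B\Gamma$ and a simplicial $\Gamma$-map~$f\colon\widetilde B\to Y$.

		Choose orbit representatives~$\tau_1,\ldots,\tau_N$ for the $n$-simplices of~$\widetilde B$ such that~$f(\tau_i)$ and~$f(\tau_j)$ are equal whenever they lie in the same orbit. Let~$V_0$ be a finite set of vertices that meets every orbit and contains the vertices of all~$\tau_i$. For each vertex~$v$ write~$f(v)=g_vy$, where~$y$ belongs to a fixed set of orbit representatives and~$g_{\gamma v}=\gamma g_v$. Put~$\Phi_v=g_v\Phi_y$, where~$\Phi_y$ is a F\o lner set in the stabiliser of~$y$. Given~$\eps>0$, we can arrange that
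		\[
			|\Phi_v\mathbin{\triangle}\Phi_w|\le\eps|\Phi_v|\qquad\text{for all $v,w\in V_0$ with $f(v)=f(w)$.}
		\]
		Let~$\Gamma'$ be a normal subgroup of finite index such that~$\bigcup_{v\in V_0}\Phi_v$ injects into~$\Gamma/\Gamma'$. Order~$\Gamma/\Gamma'$ uniformly at random, and let~$h(v)$ be the element of~$\Phi_v$ with the least coset. Then~$h$ is a simplicial $\Gamma'$-map from~$\widetilde B$ to the full simplex on the set~$\Gamma$. Its image~$Y'$ is a free $\Gamma'$-complex, because~$\Gamma$ is torsion-free.

		Fix~$\gamma\in\Gamma$. With probability at least~$1-\eps|V_0|^2$, the map~$v\mapsto h(\gamma v)$ on~$V_0$ factors through~$f$. In that event there are at most~$\cov(\Gamma)$ distinct $n$-simplices among the simplices~$h(\gamma\tau_i)$. Summing over coset representatives, the expected number of $\Gamma'$-orbits of $n$-simplices in~$Y'$ is at most~$[\Gamma:\Gamma'](\cov(\Gamma)+\eps|V_0|^2N)$. Now let~$\eps\to0$.
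	\end{proof}
\end{prop}

\subsection{Minimal volume entropy}
The next proof combines the exponential weights of Gromov's smoothing~\cite{Gromov} with random partitions of the kind used in~\cite{MPX}.

\begin{prop}\label{prop:entropy}
	If~$\Gamma$ is residually finite, then~$\kappa^\infty(\Gamma)\le\omega(\Gamma)^n$.
	\begin{proof}
		Let~$B$ be an $n$-dimensional piecewise Riemannian model. Fix~$x_0\in\widetilde B$ and numbers~$\ent(B)<s<s'$. For~$\gamma\in\Gamma$ and~$R>0$ put
		\[
			\psi_\gamma(x)=\max\bigl\{e^{-s\dist(x,\gamma x_0)}-e^{-sR},\,0\bigr\}\,,\qquad S=\sum_\gamma\psi_\gamma \,.
		\]
		As~$R\to\infty$, the function~$S$ converges uniformly to~$\sum_\gamma e^{-s\dist(x,\gamma x_0)}$. We fix~$R$ so large that~$S>0$ and~$\sum_\gamma|d\psi_\gamma|\le s'S$ almost everywhere. Let~$\Gamma'$ be a normal subgroup of finite index such that for each~$x$ the elements~$\gamma$ with~$\psi_\gamma(x)>0$ lie in distinct cosets. Attach independent exponential random variables of mean one to the cosets, and write~$\zeta_\gamma$ for the variable attached to~$\gamma\Gamma'$.

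		Let~$U_\gamma$ be the set of points~$x$ at which~$\psi_\gamma(x)/\zeta_\gamma$ is maximal among all group elements. These compact sets form a locally finite $\Gamma'$-invariant cover of~$\widetilde B$ with finitely many orbits. Their nerve~$Y$ is a free $\Gamma'$-complex. Sufficiently small open neighbourhoods have the same nerve, so there is a $\Gamma'$-map~$\widetilde B\to Y$.

		If~$\{\gamma_0,\ldots,\gamma_n\}$ is an $n$-simplex of~$Y$, then there are~$x$ and~$t>0$ with~$\zeta_{\gamma_i}=t\psi_{\gamma_i}(x)$ for all~$i$ and~$\zeta_\gamma\ge t\psi_\gamma(x)$ for all~$\gamma$. We condition on the variables of the other cosets, apply the area formula to the locally Lipschitz map~$(t,x)\mapsto(t\psi_{\gamma_i}(x))_i\in\IR^{n+1}$, and then average. Simplices of~$\widetilde B$ of dimension less than~$n$ contribute a null set. Thus the probability that~$\{\gamma_0,\ldots,\gamma_n\}$ is a simplex is at most
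		\[
			\int_{\widetilde B}\int_0^\infty e^{-tS(x)}\,t^n\sum_{i=0}^n\psi_{\gamma_i}(x)\prod_{j\ne i}|d\psi_{\gamma_j}(x)|\,dt\,dx \,.
		\]
		The sum of the inner integrals over all $(n+1)$-element subsets of~$\Gamma$ is at most
		\[
			\frac{n!}{S^{n+1}}\cdot S\cdot\frac{(s'S)^n}{n!}=(s')^n \,.
		\]
		Hence the expected number of $\Gamma'$-orbits of $n$-simplices is at most~$(s')^n\vol(B)[\Gamma:\Gamma']$. Letting~$s'\to\ent(B)$ proves the claim.
	\end{proof}
\end{prop}

\subsection{Duality groups}

\begin{prop}\label{prop:duality}
	If~$\Gamma$ is a duality group, then~$\sum_k b_k^{(2)}(\Gamma)\le 2^{n+1}\kappa^\infty(\Gamma)$.
	\begin{proof}
		Let~$Y$ realise~$\kappa(\Gamma)$. By cellular approximation we may assume~$\dim Y\le n$. Let~$Y'$ be the union of the closed $n$-simplices of~$Y$. Then~$C_*(Y,Y')$ is a complex of free $\IZ\Gamma$-modules in degrees~$0,\ldots,n-1$. Since~$H^j(\Gamma;F)=0$ for every free module~$F$ and~$j<n$, filtering by degree shows that every equivariant chain map~$C_*(E\Gamma)\to C_*(Y,Y')$ is null-homotopic. So~$C_*(E\Gamma)\to C_*(Y)$ is homotopic to a map into~$C_*(Y')$, and~$C_*(E\Gamma)$ is a homotopy retract of~$C_*(Y')$. The complex~$Y'$ has at most~$2^{n+1}\kappa(\Gamma)$ orbits of simplices, and this number bounds the sum of the $\ell^2$-Betti numbers. Finally, apply this to all subgroups of finite index.
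	\end{proof}
\end{prop}

\section{Straight simplices}

A \emph{straightening} of~$X$ assigns to each tuple~$(x_0,\ldots,x_k)$ a smooth $k$-simplex with these vertices, equivariantly under~$G$ and compatibly with faces. On a real hyperbolic space of dimension at least three we use geodesic simplices, whose volume is bounded for~$k\ge2$~\cite{Thurston}. We now treat the other irreducible spaces.

\subsection{Projective simplices}
Let~$X=\SL_m(\IR)/\SO(m)$ with~$m\ge2$. We view~$X$ as the space of positive definite matrices up to scaling, and~$\fp$ as the space of traceless symmetric matrices. As in~\cite{Savage}, the straight simplex on matrices~$q_0,\ldots,q_k$ of determinant one is~$t\mapsto[\sum_it_iq_i]$.

A $K$-invariant seminorm~$\phi$ on~$\Lambda^k\fp$ defines a $G$-invariant density on $k$-dimensional simplices. We call its integral the \emph{$\phi$-volume}. For an orthogonal projection~$\Pi$ of~$\IR^m$, let~$\fp^\Pi\subset \fp$ consist of the matrices commuting with~$\Pi$.

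\begin{prop}\label{prop:projective}
	Let~$k\ge1$ and let~$\phi$ be a $K$-invariant semialgebraic seminorm on~$\Lambda^k\fp$ that vanishes on~$\Lambda^k\fp^\Pi$ for all~$\Pi\ne0,1$. Then the $\phi$-volumes of straight $k$-simplices are uniformly bounded.

	In particular, their ordinary volumes are uniformly bounded if~$k\ge d-(m-2)$.
	\begin{proof}
		We parametrise the open simplex by~$q(a)=\sum_ie^{a_i}q_i$, where~$a_0=0$ and~$a=(a_1,\ldots,a_k)\in\IR^k$. The matrices~$M_i=e^{a_i}q(a)^{-1/2}q_i\,q(a)^{-1/2}$ form a point of the compact semialgebraic set
		\[
			\mathcal P=\Bigl\{(M_0,\ldots,M_k)\Bigm| M_i\text{ positive semidefinite},\ \sum_iM_i=1\Bigr\} \,.
		\]
		Up to a constant factor, the $\phi$-volume is~$\int J\,da$, where~$J=\phi(M_1^\circ\wedge\cdots\wedge M_k^\circ)$ and~$M^\circ$ denotes the traceless part of~$M$. The Hessian of~$\log\det q(a)$ is the quadratic form
		\[
			u\mapsto\sum_{0\le i<j\le k}\tr(M_iM_j)(u_i-u_j)^2\qquad(u_0=0) \,.
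		\]
		Let~$D$ be its determinant. Both~$J$ and~$D$ are continuous semialgebraic functions on~$\mathcal P$.

		Suppose that~$D=0$ at a point of~$\mathcal P$. Then there is a non-empty set~$I\subset\{1,\ldots,k\}$ with~$\tr(M_iM_j)=0$, and hence~$M_iM_j=0$, for all~$i\in I$ and~$j\notin I$. So~$\Pi=\sum_{i\in I}M_i$ is an orthogonal projection commuting with every~$M_j$. If~$\Pi\in\{0,1\}$, then~$\sum_{i\in I}M_i^\circ=0$. Otherwise all~$M_j^\circ$ lie in~$\fp^\Pi$ and the hypothesis applies. In both cases~$J=0$. By the \L ojasiewicz inequality~\cite[Corollary~2.6.7]{BCR}, there are~$C>0$ and~$0<\theta\le1$ with~$J\le CD^\theta$ on~$\mathcal P$.

		It remains to bound~$\int D^\theta\,da$. We have~$\det q(a)=\sum_\nu c_\nu e^{\langle\nu,a\rangle}$, where~$\nu$ runs over a fixed finite subset of~$\IZ^k$. The coefficients~$c_\nu$ are non-negative, as one sees by writing each~$q_i$ as a sum of positive semidefinite matrices of rank one and using the Cauchy--Binet formula. The Hessian above is the covariance matrix of the probability distribution~$\pi_\nu=c_\nu e^{\langle\nu,a\rangle}/\det q(a)$. Another application of Cauchy--Binet gives
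		\[
			D=\sum_{\{\nu_0,\ldots,\nu_k\}}\det(\nu_1-\nu_0,\ldots,\nu_k-\nu_0)^2\,\pi_{\nu_0}\cdots\pi_{\nu_k} \,.
		\]
		For a non-zero summand, substitute~$y_j=\langle\nu_j-\nu_0,a\rangle+\log(c_{\nu_j}/c_{\nu_0})$. The Jacobian of this substitution is a non-zero integer, so
		\[
			\int_{\IR^k}(\pi_{\nu_0}\cdots\pi_{\nu_k})^\theta\,da\le\int_{\IR^k}\Bigl(\frac{e^{y_1+\cdots+y_k}}{(1+e^{y_1}+\cdots+e^{y_k})^{k+1}}\Bigr)^\theta dy \,.
		\]
		The last integrand is at most~$e^{-\theta\max_j|y_j|}$, and it does not depend on the vertices. Since~$x\mapsto x^\theta$ is subadditive, the first claim follows. The second claim holds because~$\fp^\Pi$ has codimension at least~$m-1$ in~$\fp$.
	\end{proof}
\end{prop}

\subsection{Barycentric simplices}
Let~$X$ be as in Lemma~\ref{lem:roots}. Fix a regular $G$-orbit in the boundary at infinity, and let~$\nu_x$ be the probability measure on it that is invariant under the stabiliser of~$x\in X$. Write~$b_\theta$ for the Busemann function at~$\theta$, normalised to vanish at~$o$. The function~$\int b_\theta\,d\nu_x(\theta)$ has positive definite Hessian and a critical point at~$x$, so it is proper.
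The straight simplex of Lafont--Schmidt~\cite{LaS} sends the point with barycentric coordinates~$(a_0^2,\ldots,a_k^2)$ to the minimum point of~$\int b_\theta\,d\nu(\theta)$, where~$\nu=\sum_ia_i^2\nu_{x_i}$.

The following estimate is of the type proved in~\cite{CF,LaS,LW,Wang}. We include a short proof of the version that we need.

\begin{prop}\label{prop:barycentric}
	The volumes of straight $d$-simplices are uniformly bounded. If~$G$ does not have equal rank, the same holds for straight $k$-simplices with~$d-\rho\le k\le d$.
	\begin{proof}
		Put~$\ell=d-k$. By Lemma~\ref{lem:roots} we have~$N(V)\ge2\dim V+\ell$ for all non-zero~$V\subset\fa$. Below, $C$ denotes constants depending only on~$X$. Regard the simplex as a map~$f$ on the positive part of the unit sphere in~$\IR^{k+1}$. We bound its Jacobian at a point~$a$, and may assume~$f(a)=o$. Consider the positive definite forms~$Q_1=\int db_\theta^2\,d\nu$ and~$Q_2=\int\Hess b_\theta\,d\nu$ on~$\fp$, with eigenvalues~$\mu_1\le\cdots\le\mu_d\le1$ and~$\lambda_1\le\cdots\le\lambda_d$. Differentiating the equation~$\int db_\theta\,d\nu=0$ and using the Cauchy--Schwarz inequality gives~$|Q_2(df(u),w)|\le2|u|\,Q_1(w,w)^{1/2}$. Hence the Jacobian is at most
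		\begin{equation}\label{eqn:Jacobian}
			2^k\,\frac{(\mu_{\ell+1}\cdots\mu_d)^{1/2}}{\lambda_1\cdots\lambda_k} \,.
		\end{equation}
		Let~$v_\theta\in\fp$ be the unit vector pointing to~$\theta$ and let~$\fa_\theta$ be its centraliser in~$\fp$. By regularity, $\int\dist(v,\fa_\theta)^2\,d\nu\le CQ_2(v,v)$ for all~$v$. Let~$v_1,\ldots,v_j$ be orthonormal eigenvectors for~$\lambda_1,\ldots,\lambda_j$. If~$\lambda_j$ is small, then this frame is close to an orthonormal frame in some~$\fa_\theta$. In particular~$\lambda_{\rho+1}\ge1/C$.

		We claim that~$\mu_{\ell+2j}\le C\lambda_j$ for~$j\le\rho$. We may assume that~$\lambda_j$ is small. Consider the linear map
		\[
			L\colon\fk^j\to\fp\,,\qquad L(u_1,\ldots,u_j)=\sum_i[u_i,v_i] \,.
		\]
		For a frame spanning a subspace~$V\subset\fa$, this map has rank~$N(V)\ge\ell+2j$. By compactness of the set of orthonormal frames in the $K$-translates of~$\fa$, our map~$L$ therefore has at least~$\ell+2j$ singular values larger than~$1/C$. On the other hand,
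		\[
			|\langle[u_i,v_i],v_\theta\rangle|=|\langle u_i,[v_i,v_\theta]\rangle|\le C|u_i|\dist(v_i,\fa_\theta) \,,
		\]
		so~$Q_1(Lu,Lu)\le C\lambda_j|u|^2$. The claim follows from the min-max principle. It gives~$(\mu_{\ell+2j-1}\mu_{\ell+2j})^{1/2}\le C\lambda_j$ for~$j\le\rho$, and so~\eqref{eqn:Jacobian} is bounded.
	\end{proof}
\end{prop}

\subsection{Products and intersections}
Now let~$X=X_1\times\cdots\times X_e$ with irreducible factors of dimensions~$d_1,\ldots,d_e$. We compose the Alexander--Whitney map, the straightenings of the factors, and the shuffle map. The result is an augmentation preserving $G$-chain map~$\str$ from the complex of tuples of points of~$X$ to the singular chain complex of~$X$. For~$\bx\in X^{k+1}$, the chain~$\str(\bx)$ is a sum of boundedly many products~$\sigma_1\times\cdots\times\sigma_e$ of straight simplices with~$\sum_i\dim\sigma_i=k$. We write~$|\bx|$ for the union of their images.

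\begin{lem}\label{lem:support}
	Let~$\Gamma\subset G$ be a torsion-free irreducible lattice with~$n=\cd(\Gamma)$. There is a closed set~$Z\subset X$, which is a union of at most~$(n+1)!\,\kappa(\Gamma)$ sets~$\Gamma|\bx|$ with~$\bx\in X^{n+1}$, such that every class in~$H_n(\Gamma\backslash X;V)$, for every $\Gamma$-module~$V$, is represented by a cycle in~$\Gamma\backslash Z$.
	\begin{proof}
		Let~$Y$ realise~$\kappa(\Gamma)$, and map the vertices of its barycentric subdivision equivariantly to~$X$. Subdivision followed by~$\str$ is a $\Gamma$-chain map~$C_*(Y)\to C_*(X)$. The composition~$C_*(X)\to C_*(Y)\to C_*(X)$ is homotopic to the identity, since~$C_*(X)$ is a free resolution. So we can use the tuples coming from the subdivided $n$-simplices of~$Y$.
	\end{proof}
\end{lem}

We also need a standard inequality of integral geometry.

\begin{lem}\label{lem:Crofton}
	Let~$f\colon P\to X$ and~$\tau\colon Q\to X$ be smooth maps from compact polytopes of dimensions~$n$ and~$r$, where~$n+r=d$. Then
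	\[
		\vol\{g\in G\mid f(P)\cap g\tau(Q)\ne\emptyset\}\le\int_P\int_Q\ \max_{g\tau(y)=f(x)}\bigl|\Lambda^nd_xf\wedge g_*\Lambda^rd_y\tau\bigr|\,dy\,dx \,.
	\]
	\begin{proof}
		Choose smooth lifts~$\hat f$ and~$\hat\tau$ to~$G$. The set on the left is the image of the map~$P\times Q\times K\to G$ sending~$(x,y,k)$ to~$g=\hat f(x)k\hat\tau(y)^{-1}$. As the Haar measure is bi-invariant, the Jacobian of this map is~$|\Lambda^nd_xf\wedge g_*\Lambda^rd_y\tau|$ when~$K$ has mass one. Now apply the area formula.
	\end{proof}
\end{lem}

\section{Test subgroups}

Throughout this section, $\Gamma$ is a non-uniform lattice as in Section~\ref{sec:lattices}.
Let~$H\subset G$ be a connected semisimple subgroup that is stable under the Cartan involution. Its orbit~$X_H=Ho$ is totally geodesic. For~$g\in G$ and a simplex~$\sigma$ of~$T$, let~$F_{g,\sigma}\subset X_H$ be the set of minimum points of the function
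\[
	X_H\to\IR\,,\qquad y\mapsto\sum_{\xi\in\sigma}\exp b_\xi(gy) \,.
\]
This function is convex and real analytic. So~$F_{g,\sigma}$ is convex and contains the whole geodesic through any two of its points. If it is non-empty, it is thus a complete totally geodesic submanifold. Each~$b_\xi\circ g$ with~$\xi\in\sigma$ is constant on it, since a convex function on a line that is bounded above is constant.

\begin{defn}\label{defn:test}
	A \emph{test} for~$\Gamma$ consists of a subgroup~$H$ as above with~$\dim X_H=2s$, a torsion-free cocompact lattice~$\Lambda\subset H$, a $\Lambda$-invariant smooth ordered triangulation of~$X_H$, and a $\Lambda$-invariant subcomplex~$W$, such that the following hold:
	\begin{enumerate}[label=\textup{(T\arabic*)}]
		\item\label{T:homology} Some $\ell^2$-cycle of degree~$s$ in~$W$ is non-zero in the reduced $\ell^2$-homology of~$X_H$.
		\item\label{T:min} For every $l$-simplex~$\sigma$ of~$T$ and almost every~$g\in G$, the set~$F_{g,\sigma}$ is non-empty and has codimension larger than~$2l$ in~$X_H$.
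		\item\label{T:volume} The measure of~$\{g\in G\mid |\bx|\cap g\tau\ne\emptyset\}$ is bounded, uniformly over all~$\bx\in X^{n+1}$ and all $r$-simplices~$\tau$ of~$W$.
	\end{enumerate}
\end{defn}

Lattices~$\Lambda$ of this kind always exist~\cite{Borel63}. For the rest of the section we fix a test.

\subsection{A vanishing lemma}
We work with measurable families of chain complexes in the spirit of Gaboriau~\cite{Gaboriau}. The group~$\Lambda$ acts on the probability space~$(\Gamma\backslash G,\IP)$ by right translations. Let~$\calM=L^\infty(\Gamma\backslash G)\rtimes\Lambda$ be the crossed product von Neumann algebra.

Orient the simplices of~$T$ in a $\Gamma$-invariant way. We consider triples~$(g,\tau,\sigma)$, where~$g\in G$ and where~$\tau$ and~$\sigma$ are simplices of~$X_H$ and~$T$. The group~$\Gamma\times\Lambda$ acts freely on them by
\[
	(\gamma,\lambda)(g,\tau,\sigma)=(\gamma g\lambda^{-1},\lambda\tau,\gamma\sigma) \,.
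\]
For an invariant Borel set~$E$ of triples, let~$\calL(E)=L^2(\Gamma\backslash E)$, where we use the Haar measure in~$g$ and the counting measure in~$\tau$ and~$\sigma$. Since~$\Lambda$ acts freely on the simplices of~$X_H$, this is a Hilbert $\calM$-module. Its dimension is the measure of~$(\Gamma\times\Lambda)\backslash E$ divided by~$\vol(M)$.

Call~$E$ \emph{bounded} if it is contained in the union of the translates of a set of triples in which~$g$ runs over a compact set and~$(\tau,\sigma)$ over a finite set. In this case~$\calL(E)$ has finite dimension, and the number of~$\sigma$ with~$(g,\tau,\sigma)\in E$ is bounded independently of~$(g,\tau)$. The set of all triples is an increasing countable union of bounded sets.

Let~$\calC_{i,l}$ be the union of the modules~$\calL(E)$ over all bounded sets~$E$ of triples with~$\dim\tau=i$ and~$\dim\sigma=l$. The boundary operators of~$X_H$ and~$T$ are bounded on each~$\calL(E)$. They make~$\calC_{*,*}$ a double complex of $\calM$-modules, and we write~$\calC_*$ for its total complex.

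\begin{lem}\label{lem:vanishing}
	We have~$\dim_\calM H_s(\calC_*)=0$.
	\begin{proof}
		We filter by~$l$. It suffices to show that, for fixed~$l$, the homology of~$\calC_{*,l}$ with respect to the boundary operator~$\partial$ of~$X_H$ has dimension zero in degree~$i=s-l$.

		First let~$F\subset X_H$ be a complete totally geodesic submanifold with~$\dim F<2i$, and write~$F^R$ for the union of the simplices contained in its $R$-neighbourhood. We claim that there is~$R'\ge R$, independent of~$F$, such that every $\ell^2$-cycle of degree~$i$ in~$F^R$ is a limit of boundaries of $\ell^2$-chains in~$F^{R'}$. Indeed, $F$ is the product of a Euclidean space and a symmetric space of non-compact type. Give it a triangulation of mesh at most one that is invariant under a cocompact lattice. By Section~\ref{sec:symmetric} and the K\"unneth formula, its reduced $\ell^2$-homology vanishes in degree~$i$. Balls in~$F$ and~$X_H$ are contractible. Hence induction over skeleta gives chain maps~$C_*(F^R)\to C_*(F)\to C_*(X_H)$ approximating the nearest point projection and the inclusion, and a chain homotopy from their composition to the inclusion. These maps move supports by a distance bounded in terms of~$R$. By cocompactness of the two triangulations they can be chosen with bounded coefficients, so they extend to $\ell^2$-chains. This proves the claim.

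		By~\ref{T:min}, the claim applies to~$F_{g,\sigma}$ for all $l$-simplices~$\sigma$ and almost all~$g$. Let~$E^j_{D,R}$ be the invariant set of triples with~$\dim\tau=j$ and~$\dim\sigma=l$ such that
		\[
			\tau\subset F_{g,\sigma}^R\qquad\text{and}\qquad |b_\xi|\le D\text{ on }gF_{g,\sigma}\text{ for all }\xi\in\sigma \,.
		\]
		For fixed~$\tau$ and~$\sigma$, these conditions bound~$|b_\xi(go)|$ for all~$\xi\in\sigma$. By~\ref{R:building} and~\ref{R:volume}, the module~$\calL(E^j_{D,R})$ therefore has finite dimension. Since the functions~$b_\xi$ are constant on~$gF_{g,\sigma}$, the sets~$E^j_{D,R}$ exhaust almost all triples of bidegree~$(j,l)$ as~$D,R\to\infty$.

		Let~$\mathcal B=\partial\bigl(\calC_{i+1,l}\cap\calL(E^{i+1}_{D,R'})\bigr)$. Chains of bounded support are dense in~$\calL(E^{i+1}_{D,R'})$, and the closure of the range of a decomposable operator is the direct integral of the closures of the ranges. By the claim, the closure~$\overline{\mathcal B}$ thus contains all cycles in~$\calL(E^i_{D,R})$. As~$\overline{\mathcal B}$ has finite dimension, $\overline{\mathcal B}/\mathcal B$ has dimension zero.

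		Finally, let~$E$ be a bounded set of triples of bidegree~$(i,l)$. We have shown that the cycles in~$\calL(E\cap E^i_{D,R})$ have an image of dimension zero in homology. Their codimension among all cycles in~$\calL(E)$ is at most~$\dim_\calM\calL(E\setminus E^i_{D,R})$, which tends to zero as~$D,R\to\infty$. Taking the union over all~$E$ finishes the proof.
	\end{proof}
\end{lem}

\subsection{The lower bound}

\begin{prop}\label{prop:test}
	We have~$\kappa(\Gamma)\ge c\cdot\vol(M)$, where~$c>0$ depends only on~$G$, on~$r$, and on the data of the test.
	\begin{proof}
		Let~$Z$ be as in Lemma~\ref{lem:support} and fix~$\eta>0$. All chains have complex coefficients.

		\emph{Step 1: A chain map away from~$Z$.}
		Let~$\St=\widetilde H_{r-1}(T)\subset C_{r-1}(T)$. By~\ref{R:building}, the complex
		\[
			A_*=\bigl(0\to\St\to C_{r-1}(T)\to\cdots\to C_0(T)\bigr)
		\]
		is a resolution of~$\IC$. By~\ref{R:boundary} there is an augmentation preserving $\Gamma$-chain map from the singular chains of~$\partial\overline X$ to~$C_*(T)$. It extends to a $\Gamma$-chain map~$\varphi\colon C_*(\overline X)\to A_*$. The component~$\varphi_r$ is a cocycle that vanishes on~$\partial\overline X$. So its class in~$H^r(M;\St)$ comes from~$H^r_c(M;\St)\cong H_n(M;\St)$. By Lemma~\ref{lem:support} and naturality of Poincar\'e duality, it even comes from~$H^r_c(U;\St)$, where~$U$ is the open $\eta$-neighbourhood of~$\Gamma\backslash Z$.

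		For any $\Gamma$-map~$\beta\colon C_{r-1}(X)\to\St$ we may add~$\beta$ to~$\varphi_{r-1}$ and~$\beta\partial$ to~$\varphi_r$. We thus obtain an augmentation preserving $\Gamma$-chain map~$\varphi\colon C_*(X)\to A_*$ that vanishes on all singular $r$-simplices at distance more than~$\eta$ from~$Z$.

		\emph{Step 2: Restriction to the translates of~$X_H$.}
		Choose a Borel $\Gamma$-map~$\pi\colon X\to X$ with countable image that moves points by less than~$\eta$. Subdivide~$X_H$ barycentrically until the mesh is less than~$\eta$. For~$g\in G$, send a simplex~$(y_0,\ldots,y_j)$ of the subdivision to the iterated geodesic cone on~$(\pi(gy_0),\ldots,\pi(gy_j))$, and then apply~$\varphi$. Precomposing with the subdivision operator gives augmentation preserving chain maps~$\varphi_g$ from the simplicial chains of the original triangulation of~$X_H$ to~$A_*$. They depend measurably on~$g$ and satisfy
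		\[
			\varphi_{\gamma g\lambda^{-1}}(\lambda\tau)=\gamma\varphi_g(\tau) \,.
		\]
		Since balls are convex, $\varphi_g(\tau)=0$ for every $r$-simplex~$\tau$ with~$\dist(g\tau,Z)>3\eta$.

		Fix a bounded set~$E$ of triples and a number~$D$. Call a simplex~$\tau$ of~$W$ \emph{bad for~$g$} in the following two cases:
		\begin{itemize}
			\item $\dim\tau=r$ and~$\dist(g\tau,Z)\le3\eta$;
			\item $\dim\tau<r$, and~$\varphi_g(\tau)$ has a coefficient of absolute value larger than~$D$ or involves a simplex~$\sigma$ with~$(g,\tau,\sigma)\notin E$.
		\end{itemize}
		For fixed~$\tau$ these conditions depend only on~$\Gamma g$. The probability of the second case tends to zero as~$E$ and~$D$ increase. Let~$W_g\subset W$ be the subcomplex of simplices without bad faces. Then~$\varphi_g$ restricts to a chain map~$C_*(W_g)\to C_*(T)$.

		\emph{Step 3: Comparing dimensions.}
		Consider the complex of Hilbert $\calM$-modules~$\calL_*=L^2(\Gamma\backslash G)\otimes\ell^2C_*(X_H)$. Let~$\calL''_*\subset\calL'_*\subset\calL_*$ be the subcomplexes of families of chains that are supported in~$W_g$ and in~$W$, respectively. The Alexander--Whitney diagonal of~$W_g$ followed by~$\id\otimes\varphi_g$ defines a chain map~$\calL''_*\to\calC_*$. Indeed, by the definition of~$W_g$ its values are supported in one bounded set of triples, and its matrices have bounded entries, with boundedly many non-zero entries in each row and column. The augmentation of~$C_*(T)$ defines a chain map~$\calC_*\to\calL_*$. Both maps are $\calM$-linear, and their composition is the inclusion. By Lemma~\ref{lem:vanishing}, the $s$-cycles of~$\calL''_*$ have an image of dimension zero in the reduced homology of~$\calL_*$.

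		The $s$-cycles of~$\calL'_*$ have an image of some dimension~$b$. This number is the von Neumann dimension over~$\Lambda$ of the corresponding image for~$W\subset X_H$. So it depends only on the test, and it is positive by~\ref{T:homology}. Additivity of the dimension gives
		\[
			b\le\dim_\calM(\calL'_s/\calL''_s)=\sum_\tau\IP(\tau\not\subset W_g) \,,
		\]
		where~$\tau$ runs over representatives of the $\Lambda$-orbits of $s$-simplices of~$W$. Let~$N$ be the number of these orbits. We first let~$E$ and~$D$ increase and then let~$\eta\to0$. As~$Z$ is closed, we find an $r$-simplex~$\tau$ of~$W$ with
		\[
			\IP(g\tau\cap Z\ne\emptyset)\ge\frac{b}{2^{s+1}N} \,.
		\]
		If~$C$ is the bound in~\ref{T:volume}, then the left-hand side is at most~$C(n+1)!\,\kappa(\Gamma)/\vol(M)$. This proves the proposition.
	\end{proof}
\end{prop}

\section{The covolume of lattices}

It remains to construct tests.

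\subsection{Twisted forms of the maximal compact subgroup}
In this subsection~$G$ is simple. Let~$\epsilon$ be a homomorphism from the root lattice to~$\{\pm1\}$, and call a root~$\alpha$ \emph{odd} if~$\epsilon(\alpha)=-1$. Compose the Cartan involution with the automorphism of~$\fg$ that acts on each root space~$\fg_\alpha$ by~$\epsilon(\alpha)$ and fixes the centraliser of~$\fa$. Let~$H_\epsilon$ be the connected subgroup whose Lie algebra~$\fh_\epsilon$ is the fixed algebra of this involution. These groups were introduced by Oshima and Sekiguchi~\cite{OS}. The algebra~$\fh_\epsilon$ is isomorphic to a real form of~$\fk\otimes\IC$, and~$\fh_\epsilon\cap\fp$ is the sum of the spaces~$\fp_\alpha$ with~$\alpha$ odd. Moreover, $H_\epsilon$ has finitely many orbits on the set of Weyl chambers at infinity, and every open orbit contains a chamber of~$\fa$~\cite{OS,Matsuki}.

For~$V\subset\fa$, let~$N_\epsilon(V)$ be the sum of~$m_\alpha$ over the odd positive roots that do not vanish on~$V$.

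\begin{lem}\label{lem:signature}
	Suppose that~$G$ does not have equal rank. Then there is~$\epsilon$ such that~$H_\epsilon$ is semisimple of equal rank and every~$V\subset\fa$ of dimension~$j\ge1$ satisfies~$N_\epsilon(V)\ge 2j-1$, with one exception: in type~\ref{type:SL} with~$j=m-1$ we only assert~$N_\epsilon(V)\ge j$.
	\begin{proof}
		In type~\ref{type:mult}, let all simple roots be odd. At least~$j$ of them do not vanish on~$V$, so~$N_\epsilon(V)\ge2j$. If~$G$ is complex, then~$i\fa$ is a compact Cartan subalgebra of the simple algebra~$\fh_\epsilon$. Otherwise~$\fk$ is simple of type~$B$, $C$, or~$F_4$, and all its real forms have equal rank.

		In type~\ref{type:SO}, the positive roots are~$e_i\pm e_k$ for~$i<k\le q$, with multiplicity one, and~$e_i$, with multiplicity~$p-q$. Put~$\epsilon(e_i)=-1$ exactly for~$i\le2$. Then~$\fh_\epsilon=\fso(p-2,2)\oplus\fso(2,q-2)$ has equal rank. The sum of~$m_\alpha\alpha(v)^2/|\alpha|^2$ over the odd positive roots is, in orthonormal coordinates,
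		\[
			(p-2)(v_1^2+v_2^2)+2(v_3^2+\cdots+v_q^2)\ge2|v|^2 \,,
		\]
		and~\eqref{eqn:trace} applies.

		In type~\ref{type:E6}, the algebra~$\fk$ has type~$C_4$. Put~$\epsilon(\alpha)=(-1)^{\langle\alpha,\beta^\vee\rangle}$ for a fixed root~$\beta$. The even roots form a system of type~$A_5+A_1$. The form~$\sum\alpha(v)^2/|\alpha|^2$ equals~$6|v|^2$ when summed over all positive roots, and it is at most~$3|v|^2$ when summed over the even ones. So~\eqref{eqn:trace} gives~$N_\epsilon(V)\ge3j$.

		In type~\ref{type:SL}, choose~$\epsilon$ with~$\fh_\epsilon=\fso(2,m-2)$. The odd positive roots are the edges of the complete bipartite graph~$K_{2,m-2}$ on the set of coordinates. Partition the coordinates according to their restrictions to~$V$. There are~$t\ge j+1$ parts, and~$N_\epsilon(V)$ counts the edges between different parts. If the two distinguished vertices lie in the same part, there are at least~$2(t-1)$ such edges. Otherwise there are at least~$(m-2)+(t-2)\ge m+j-3$. This is at least~$2j-1$ for~$j\le m-2$, and it is always at least~$j$.
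	\end{proof}
\end{lem}

\subsection{The main theorem}
We return to a semisimple group~$G=G_1\times\cdots\times G_e$ and a non-uniform lattice~$\Gamma$ as in Section~\ref{sec:lattices}.

\begin{lem}\label{lem:min}
	Let~$H$ be a product of subgroups~$H_{\epsilon_i}\subset G_i$, where~$i$ runs over a set~$I$ of indices. Let~$\sigma$ be an $l$-simplex of~$T$. For almost every~$g$ the set~$F_{g,\sigma}$ is non-empty, and its codimension in~$X_H$ is at least~$\sum_{i\in I}N_{\epsilon_i}(V_i)$ for some subspaces~$V_i\subset\fa\cap\fg_i$ of dimension~$l+1$.
	\begin{proof}
		By~\ref{R:Busemann}, the centres of the functions~$b_\xi\circ g$ with~$\xi\in\sigma$ lie in the translate by~$g^{-1}$ of a fixed chamber. For almost every~$g$, the $i$-th component of this translate lies in an open $H_{\epsilon_i}$-orbit for each~$i\in I$. After multiplying~$g$ on the right by an element of~$H$, we may assume that these components are chambers of~$\fa\cap\fg_i$. Then the $i$-th components of the gradients at~$o$ span a subspace~$V_i\subset\fa\cap\fg_i$, which has dimension~$l+1$ by~\ref{R:Busemann}. As~$T_oX_H$ is orthogonal to~$\fa$, we have~$o\in F_{g,\sigma}$. The Hessians of all the functions~$b_\xi\circ g$ vanish on~$T_oF_{g,\sigma}$. So this space lies in the sum, over~$i\in I$, of the spaces~$\fp_\alpha$ for which~$\alpha$ is an odd root of~$G_i$ vanishing on~$V_i$.
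	\end{proof}
\end{lem}

\begin{prop}\label{prop:SL}
	Let~$G=\PSL_m(\IR)$ with~$m\ge9$, and suppose that~$r=m-1$. Let~$H$ be the image of the group~$\SO(m-5,4)^\circ$, acting on~$\IR^m=\IR^{m-1}\oplus\IR$ through the first summand. Then~$H$, together with any~$\Lambda$, any triangulation, and~$W=X_H$, is a test for~$\Gamma$.
	\begin{proof}
		Property~\ref{T:homology} holds because~$H$ has equal rank.

		For~\ref{T:volume}, define a seminorm on~$\Lambda^n\fp$ by~$\phi(\zeta)=\max|\zeta\wedge k_*\zeta'|$, where~$k\in K$ and~$\zeta'$ runs over the unit simple $r$-vectors in~$\fh\cap\fp$. It is $K$-invariant and semialgebraic. Let~$\Pi\ne0,1$ be an orthogonal projection. Then~$\Lambda^n\fp^\Pi=0$, unless~$\fp^\Pi$ is the kernel of the surjection
		\[
			\fp\to\IR^m/\IR v\,,\qquad A\mapsto Av
		\]
		for a non-zero vector~$v$. If~$\phi$ did not vanish on~$\Lambda^n\fp^\Pi$, this map would be surjective on~$k_*(\fh\cap\fp)$ for some~$k$. Then~$H$ would have an open orbit in the projective space of~$\IR^m$. This is impossible, since the quadratic form on~$\IR^{m-1}$ divided by the square of the last coordinate is a non-constant invariant rational function. So Proposition~\ref{prop:projective} bounds the $\phi$-volume of straight $n$-simplices, and Lemma~\ref{lem:Crofton} gives~\ref{T:volume}.

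		We turn to~\ref{T:min}. An $l$-simplex~$\sigma$ is a flag of~$l+1$ proper non-zero subspaces of~$\IR^m$. We may normalise the functions~$b_\xi$ so that~$\exp b_\xi(go)=\|g^{-1}w_\xi\|^2$, where~$w_\xi$ is a Pl\"ucker vector of the subspace~$\xi$. Put~$w=(w_\xi)_{\xi\in\sigma}$. Then~$F_{g,\sigma}$ is non-empty whenever the orbit of~$g^{-1}w$ under~$\SO(m-5,4)^\circ$ is closed.

		Let~$\mathcal V$ be the Zariski closure of~$\SL_m(\IC)w$, and let~$H_\IC$ be the complexification of~$\SO(m-5,4)$. The points of~$\mathcal V$ whose $H_\IC$-orbit is closed and of maximal dimension form a Zariski open set. This set is non-empty. Indeed, $H_\IC$ is conjugate in~$\SL_m(\IC)$ to the standard subgroup~$\SO_{m-1}(\IC)$. For that subgroup every real vector is a critical point of the norm on its orbit, and so has a closed orbit~\cite{KN}. Moreover, the real vectors are Zariski dense in~$\mathcal V$. It follows that the complex orbit of~$g^{-1}w$ is closed for almost every real~$g$. The real orbit is a connected component of its set of real points, so it is closed as well.

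		Let~$y\in F_{g,\sigma}$. Tangent vectors to~$F_{g,\sigma}$ at~$y$ correspond to elements~$A\in\fh$ that are symmetric for the inner product defined by~$y$, and for which the corresponding norm of each~$e^{tA}g^{-1}w_\xi$ is constant in~$t$. Such an~$A$ annihilates~$g^{-1}w$, and so preserves the flag~$g^{-1}\sigma$. It also preserves the projections of the members of this flag to~$\IR^{m-1}$, and their intersections with~$\IR^{m-1}$. For almost every~$g$, either the projections or the intersections contain a flag of at least~$\max\{1,l\}$ proper non-zero non-degenerate subspaces. All these elements~$A$ therefore preserve one orthogonal decomposition of~$\IR^{m-1}$ into~$t\ge\max\{2,l+1\}$ non-zero summands, say of signatures~$(p_i,q_i)$.

		The trace form is positive definite on the space of these~$A$, and its positive index on~$\bigoplus_i\fso(p_i,q_i)$ is~$\sum_ip_iq_i$. So the codimension of~$F_{g,\sigma}$ is at least~$4(m-5)-\sum_ip_iq_i$. This is the number of edges between different parts in a partition of the vertices of~$K_{m-5,4}$ into~$t$ parts. Since~$m-5\ge4$, at least four edges leave each part. The codimension is thus at least~$2t>2l$.
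	\end{proof}
\end{prop}

\begin{thm}\label{thm:main}
	There is a constant~$c>0$, depending only on~$G$, such that every non-exceptional torsion-free irreducible lattice~$\Gamma\subset G$ satisfies
	\[
		c\cdot\vol(\Gamma\backslash X)\le\kappa^\infty(\Gamma)\le\min\bigl\{\simp(\Gamma),\ \cov(\Gamma),\ \omega(\Gamma)^{\cd(\Gamma)}\bigr\} \,.
	\]
	\begin{proof}
		The group~$\Gamma$ is finitely generated and linear, hence residually finite. So the second inequality follows from Propositions~\ref{prop:covers} and~\ref{prop:entropy}. The hypotheses pass to subgroups of finite index, and it remains to show~$\kappa(\Gamma)\ge c\cdot\vol(\Gamma\backslash X)$.

		Suppose that~$\Gamma$ is uniform. The set~$Z$ of Lemma~\ref{lem:support} carries the fundamental class, so~$Z=X$. Only the products with~$\dim\sigma_i=d_i$ for all~$i$ contribute to the volume of~$|\bx|$. This volume is therefore bounded, by Propositions~\ref{prop:projective} and~\ref{prop:barycentric} and the bound for geodesic simplices, and the claim follows.

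		Now let~$\Gamma$ be non-uniform. If~$G$ has equal rank, we use~\ref{R:boundary} and Proposition~\ref{prop:duality}. Otherwise we exhibit a test whose data depend only on~$G$ and~$r$, and apply Proposition~\ref{prop:test}. There are three cases.

		\emph{Case 1: Some factor, say~$G_1$, has type~\ref{type:mult}, \ref{type:SO}, or~\ref{type:E6}, or it has type~\ref{type:SL} and~$r\le m-2$.}
		Let~$H=H_\epsilon\subset G_1$ be given by Lemma~\ref{lem:signature}, and let~$W=X_H$. Then~\ref{T:homology} holds. Since~$l+1\le r$, Lemmas~\ref{lem:signature} and~\ref{lem:min} show that~$F_{g,\sigma}$ has codimension at least~$2l+1$, which is~\ref{T:min}.
		Apply Lemma~\ref{lem:Crofton} to a product~$\sigma_1\times\cdots\times\sigma_e$ of straight simplices. As~$X_H$ is tangent to~$X_1$, the integrand vanishes unless~$\dim\sigma_1=d_1-r$ and~$\dim\sigma_i=d_i$ for~$i>1$. In these dimensions all the simplices~$\sigma_i$ have bounded volume. For~$\sigma_1$ this uses that~$r$ is at most the real rank of~$G_1$, that~$d_1-r\ge2$ if~$X_1$ is hyperbolic, and that~$r\le m-2$ in type~\ref{type:SL}. This gives~\ref{T:volume}.

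		If Case~1 does not apply, then some factor is~$\PSL_m(\IR)$ with~$m\ge3$ and~$r=m-1$. The absolutely simple group over a number field~$\IK$ that defines~$\Gamma$ is then split of type~$A_{m-1}$. The field~$\IK$ is totally real, because there is no complex factor. So all factors of~$G$ are~$\PSL_m(\IR)$.

		\emph{Case 2: $\IK\ne\IQ$.}
		Then~$e\ge2$. Let~$H=H_1\times H_2$, where~$H_i\subset G_i$ is the subgroup of Lemma~\ref{lem:signature}, and let~$\Lambda=\Lambda_1\times\Lambda_2$. Each~$X_{H_i}$ has dimension~$2(m-2)$. We give~$X_H$ the product triangulation and let~$W$ be the product of the $(m-2)$-skeleta of the two factors. Property~\ref{T:homology} follows from the K\"unneth formula. By Lemmas~\ref{lem:signature} and~\ref{lem:min}, the codimension of~$F_{g,\sigma}$ is at least~$2(l+1)$, which gives~\ref{T:min}. A simplex of~$W$ projects to each factor of~$X$ with rank at most~$m-2$. So the integrand in Lemma~\ref{lem:Crofton} vanishes unless~$d_i-(m-2)\le\dim\sigma_i\le d_i$ for all~$i$. Now~\ref{T:volume} follows from Proposition~\ref{prop:projective}.

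		\emph{Case 3: $\IK=\IQ$.}
		Then~$\Gamma$ is abstractly commensurable with~$\SL_m(\IZ)$. Since it is not exceptional, we have~$m\ge9$, and Proposition~\ref{prop:SL} provides the test.
	\end{proof}
\end{thm}

\begin{rem}\label{rem:exceptions}
	Condition~\ref{T:min} for the top-dimensional simplices of~$T$ forces~$\dim X_H\ge2r$. For~$\SL_m(\IZ)$, our verification of~\ref{T:volume} uses that~$H$ has no open orbit in projective space. Among the groups~$\SO(p,q)$ of equal rank with~$p+q=m-1$, the inequality~$pq\ge2(m-1)$ can be satisfied only if~$m\ge9$. This is the reason for the six exceptional classes. We have no evidence that the theorem fails for them.
\end{rem}

\end{document}
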